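\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Oo}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathbf M}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{Integrality of Swan classes via traces of defects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the higher-dimensional Hasse--Arf theorem conjectured by Kato and Saito: on every compactification, the Swan class of a smooth sheaf on a smooth variety is represented by a 0-cycle with integer coefficients. The variety may have any dimension, and the ground field may be perfect of positive characteristic or local of mixed characteristic. The main step is to recognise the intersection with the logarithmic diagonal as a trace on a 2-category of defects. Its values on symmetry defects then turn out to be combinations of characters with coefficients in the integral Chow group.
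\end{abstract}

\tableofcontents

\section{Introduction and summary}

The Swan conductor of a Galois representation of a local field is defined as an average over a finite group. By the Hasse--Arf theorem it is nevertheless an integer. Kato and Saito extended the conductor to sheaves on varieties of arbitrary dimension, over a perfect field in \cite{KS08} and over a local field in \cite{KS13}. Their \textsl{Swan class} is a 0-cycle class on the boundary of a compactification. Its definition involves roots of unity and two denominators, the order of a Galois group and the degree of an alteration. They conjectured that it is integral, see \cite[Conj.\,4.3.7]{KS08} and \cite[Sect.\,7]{KS13}.

Kato and Saito proved this for surfaces over a perfect field and for curves over a local field. Both proofs use Kato's theory of rank one sheaves on 2-dimensional schemes. Over a perfect field, the characteristic cycle of \cite{Sai} provides an integral class that is expected to agree with the Swan class. Partial comparisons are in \cite{UYZ,YZ}, and the functoriality of characteristic cycles is studied in \cite{Abe1,SXY}. The related conjecture of Serre on isolated fixed points was proved in equal characteristic by Abe \cite{Abe2}. To our knowledge, integrality of the Swan class has remained open in higher dimensions.

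\medskip

Let $k$ be a perfect field of characteristic $p>0$, and let $\ell\neq p$ be a prime. We treat two cases together. In the \textsl{geometric case}, $S=\Spec k$ and $U$ is a smooth variety over~$k$. In the \textsl{arithmetic case}, $S=\Spec\Oo_K$ for a complete discretely valued field~$K$ of characteristic~0 with residue field~$k$, and $U$ is a smooth variety over~$K$. Let $\mathcal F$ be a smooth $\overline{\mathbb F}_\ell$-sheaf on~$U$, trivialised by a connected Galois cover $V\to U$ with group~$G$. For a compactification~$X$ of~$U$ over~$S$, let $\Sigma_X\subset X_k\setminus U$ be the wild ramification locus of the cover, recalled in Section~\ref{subsec:Swan}. Our main result is:

\begin{theorem}\label{thm:main}
For every compactification $X$, the Swan class
\[
\Sw(\mathcal F)\in \CH_0(\Sigma_X)\otimes\Q(\zeta_{p^\infty})
\]
lies in the image of $\CH_0(\Sigma_X)$. If $k$ is finite, the integral lifts can be chosen compatibly for all~$X$.
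\end{theorem}

This covers $\overline\Q_\ell$-sheaves as well, since their Swan class is defined by reduction modulo~$\ell$. Two parts of the conjectures are not proved here. Kato and Saito phrase them in the inverse limit over all compactifications, and for infinite~$k$ we obtain a lift on each~$X$ but not a compatible system of lifts. Also, \cite{KS13} allows $U$ to meet the special fibre, and allows $K$ of characteristic~$p$ under a tameness assumption. We do not treat these variants.

The Swan class is built from logarithmic Lefschetz classes $\lambda(\sigma)\in\CH_0(\Sigma_X)_\Q$ of elements $\sigma\in G$. We deduce Theorem~\ref{thm:main} from the following description of these classes.

\begin{theorem}\label{thm:character}
There are finitely many integer-valued virtual characters $\psi_j$ of~$G$ and classes $z_j\in\CH_0(\Sigma_X)$ such that
\[
\lambda(\sigma)=\sum_j\psi_j(\sigma)\,z_j
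\]
for all $\sigma\in G$ of order divisible by~$p$. In particular $\lambda(\sigma^i)=\lambda(\sigma)$ if $i$ is prime to the order of~$\sigma$.
\end{theorem}

Our picture of symmetry defects and their amplitudes is taken from the work of Brunner, Carqueville, Fragkos and Roggenkamp on extended defect TQFTs \cite{BCFR}. They organise all defects into one 2-category, so that defects can be moved around closed curves without changing amplitudes. They then insert symmetry defects and compute with Koszul matrix factorisations. Our argument resembles this strategy, though it uses none of their theorems. Our bulk theories are schemes over~$V$, our defects are coherent kernels, and the amplitude of a circle is the intersection with the logarithmic diagonal. That defects can be moved around the circle says that this amplitude is a trace (Section~\ref{sec:traces}). A trace extends to complexes, and so assigns amplitudes to symmetries of singular schemes. This allows us to cut along the bad locus of an alteration, and replaces resolution of singularities. On a semistable scheme the amplitude of a symmetry is a classical Swan character times amplitudes in lower dimension (Section~\ref{sec:semistable}). In the arithmetic case this comes from a Koszul factorisation of rank one. Induction on the dimension completes the proof (Section~\ref{sec:integrality}).

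Several other ideas are borrowed. The passage to singular schemes is a form of the weight complex of Gillet--Soul\'e \cite{GS} and Bondarko \cite{Bon}. The appearance of the Swan character after a semistable alteration goes back to \cite{KS04}. Reduction by equivariant alterations is used for independence of~$\ell$ in \cite{Vid,Zhe}. Categorical traces and matrix factorisations were brought to conductor formulas by To\"en--Vezzosi \cite{TV} and Beraldo--Pippi \cite{BP}.

\section{Logarithmic intersections and Swan classes}

This section collects the results that we quote. Section~\ref{subsec:log} concerns the intersection with the logarithmic diagonal, Section~\ref{subsec:Swan} the Swan class, and Section~\ref{subsec:alt} equivariant alterations. Pullbacks, pushforwards and tensor products of complexes are derived, and so are fibre products unless they only serve to name a subscheme. A fixed point of an automorphism means a point of its fixed scheme.

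\subsection{Models and logarithmic products}\label{subsec:log}

Let $\Omega\subset G$ be the set of elements of order divisible by~$p$. A \textsl{datum} $(Y,X,B,\Phi)$ consists of
\begin{itemize}
\item a proper $S$-scheme $Y$ with $G$-action and a $G$-invariant map to a proper $S$-scheme~$X$,
\item an effective Cartier divisor $B\subset X$, which contains $X_k$ in the arithmetic case and may be empty in the geometric case,
\item a closed subset $\Phi\subset X_k$ which contains the images of all points of~$Y_k$ fixed by an element of order~$p$, and hence of those fixed by an element of~$\Omega$.
\end{itemize}
We write $V\subset Y$ for the complement of the preimage of~$B$. In a general datum $G$ need not act freely on~$V$. A \textsl{model} is a proper $Y$-scheme~$Z$, and $Z^\circ\subset Z$ is the preimage of~$V$. A morphism of models of \textsl{degree} $\sigma\in G$ is a morphism that covers~$\sigma$. A model is \textsl{good} if it is regular and $Z\setminus Z^\circ$ is a strict normal crossings divisor $D=D_1+\dots+D_n$.

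Let $\A=[\mathbb A^1/\Gm]$ over~$S$. It classifies line bundles with a section, cf.\ \cite{Ols}. The components of~$D$ define a map $Z\to\A^n$, and the \textsl{logarithmic product} and \textsl{logarithmic diagonal} are
\[
P=Z\times_{\A^n}Z\,,\qquad \Delta\colon Z\longrightarrow P\,.
\]
Locally $P$ is obtained from $Z\times_SZ$ by adjoining units $u_i$ with $1\otimes x_i=u_i(x_i\otimes 1)$, where $x_i$ is an equation of~$D_i$. It is a classical scheme. In the geometric case it is smooth, and in the arithmetic case it is locally a hypersurface in a smooth $Z$-scheme.

The divisor $B$ pulls back to $\sum_il_iD_i$ with all $l_i>0$, which gives a map $P\to X\times_\A X$. Let $P_\sigma\subset P$ be the closed set of points that map to the diagonal of $X\times_\A X$ and to the graph of~$\sigma$ in $Y\times_SY$. Its part over~$V$ is $Z^\circ\times_{V,\sigma}Z^\circ$, the scheme of pairs whose images in~$V$ are related by~$\sigma$.

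Let $\sigma\in\Omega$, and let $\N$ be a bounded coherent complex on~$P$ with support in~$P_\sigma$. Put $\mathcal H_q=\Tor^P_q(\Oo_\Delta,\N)$ and consider
\begin{equation}\label{eq:stable}
\sum_q(-1)^q[\mathcal H_q]\quad\text{(geometric case)},\qquad
[\mathcal H_{2q}]-[\mathcal H_{2q+1}]\ \text{ for } q\gg0\quad\text{(arithmetic case)}.
\end{equation}
This is a class in $G_0$ of the special fibre of $\Delta^{-1}(P_\sigma)$, which maps to~$\Phi$. We push it forward to~$\Phi$, apply the Riemann--Roch transformation \cite[Ch.\,18]{Ful}, and keep the 0-dimensional part. The result is denoted $\lambda_Z(\N)\in\CH_0(\Phi)_\Q$.

\begin{proposition}[Kato--Saito]\label{prop:KS}
\begin{enumerate}
\item[(i)] The class \eqref{eq:stable} is well defined and additive in~$\N$. The same holds for bounded coherent complexes on any $P$-scheme of finite type, and the class commutes with proper pushforward.
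\item[(ii)] If $Z$ is connected and the support of $\N$ has dimension less than $\dim Z$, then $\lambda_Z(\N)=0$. In the geometric case, if the support has dimension $\dim Z$, then $\lambda_Z(\N)$ is the refined Gysin pullback $\Delta^!$ of the cycle of~$\N$.
\item[(iii)] If $\N$ is supported over~$D$, then $\lambda_Z(\N)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the arithmetic case these are the basic properties of the localised intersection product, see \cite[Sect.\,3.2--3.4]{KS04} and \cite[Sect.\,4 and 5.1]{KS13}.\footnote{Kato and Saito also use the product relative to the logarithmic structure of~$S$. Our arguments apply to it as well. The polynomial $F$ in Section~\ref{subsec:trait} is then divided by a uniformiser of~$K$, which changes only the integer~$\kappa_v$.}

In the geometric case $\Delta$ is a regular immersion, so (i) is clear and (ii) follows from \cite[Thm.\,18.3]{Ful}. For (iii) we recall the argument of \cite[Sect.\,3.2]{KS08}. We may assume that $\N$ is a sheaf on $P|_{D_i}$, which is a $\Gm$-torsor over the logarithmic product of~$D_i$. Over the diagonal this torsor is $\Gm\times D_i$, with coordinate~$u_i$. The pullback $\N'$ of~$\N$ to $\Gm\times D_i$ is bounded, and $\Delta^*\N$ is the cone of $u_i-1$ on~$\N'$. The support of $\N'$ lies in $\{u_i^{l_i}=1\}$, so it is finite over~$D_i$, and it maps to~$\Phi$. Hence the cone has class $[\N']-[\N']=0$.
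\end{proof}

By (iii) and the localisation sequence, $\lambda_Z$ descends to a linear map
\begin{equation}\label{eq:lambdaZ}
\lambda_Z\colon G_0\big(Z^\circ\times_{V,\sigma}Z^\circ\big)_\Q\longrightarrow\CH_0(\Phi)_\Q\,,\qquad\sigma\in\Omega\,.
\end{equation}

\subsection{The Swan class}\label{subsec:Swan}

Now let $V\to U\subset X$ be as in the introduction. For a $G$-equivariant compactification $Y$ of~$V$ over~$X$, consider the image in~$X_k$ of the points of $Y_k$ fixed by an element of order~$p$. These closed sets decrease as $Y$ is refined. The smallest one is the \textsl{wild ramification locus}~$\Sigma_X$.\footnote{It is contained in the supports used in \cite{KS08,KS13}, so our statements imply those with their supports. Indeed, logarithmic structures do not shrink it further. After a blow-up, a given boundary divisor and its translates under an element $\sigma$ of order~$p$ are locally totally ordered, hence equal near a fixed point. If $t$ is a local equation, the value of $\sigma(t)/t$ at that point is a $p$-th root of unity, hence~1.}

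We choose $Y$ that realises $\Sigma_X$. After blowing up $X\setminus U$ and refining~$Y$, we obtain a datum with $U=X\setminus B$ and $\Phi$ mapping to~$\Sigma_X$. It is enough to prove our theorems in $\CH_0(\Phi)$ and push forward.

Let $\varphi\colon Z\to Y$ be an alteration of degree~$m$ with $Z$ good, and let $\Gamma_\sigma\subset V\times_SV$ be the graph of $\sigma\in\Omega$. The \textsl{logarithmic Lefschetz class} is
\begin{equation}\label{eq:Lefschetz}
\lambda(\sigma)=\frac1m\,\lambda_Z\big((\varphi\times\varphi)^*\Oo_{\Gamma_\sigma}\big)\,.
\end{equation}
In the notation of \cite{KS08,KS13} it is the pushforward of $-s_{V/U}(\sigma)$. It does not depend on~$Z$, as Lemma~\ref{lem:compare} will also show. Let $\beta$ be the Brauer character of the representation of~$G$ that corresponds to~$\mathcal F$. We call $\sigma$ a \textsl{$p$-element} if its order is a power of~$p$. The \textsl{Swan class} is
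\begin{equation}\label{eq:Swan}
\Sw(\mathcal F)=\frac1{|G|}\sum_{\sigma\neq1\ p\text{-element}}\big(\beta(1)-\beta(\sigma)\big)\,\lambda(\sigma)\,.
\end{equation}
In \cite{KS08} this is called the naive Swan class, and the Swan class is its rational part. Theorem~\ref{thm:main} shows that the two agree.

The following vanishing is due to Kato and Saito. We include a proof because we need it with supports in~$\Phi$.

\begin{lemma}\label{lem:tame}
If $\sigma\in\Omega$ is not a $p$-element, then $\lambda(\sigma)=0$.
\end{lemma}

\begin{proof}
Some power $\rho$ of $\sigma$ has prime order $q\neq p$. Let $Y'\to Y$ be the blow-up of the fixed scheme of~$\rho$, which is disjoint from~$V$. Its exceptional divisor is $\sigma$-stable and gives a map $Y'\to\A$. Choose $Z$ over~$Y'$. The closure of $Z^\circ\times_{V,\sigma}Z^\circ$ in~$P$ maps to the graph of~$\sigma$ in $Y'\times_\A Y'$. We show that it does not meet $\Delta$ in the special fibre, which proves the claim.

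Otherwise there is a fixed point $y\in Y'_k$ of~$\sigma$ at which $\sigma(t)/t$ has value~1, where $t$ is an equation of the exceptional divisor. Then $\rho^j(t)/t$ has value~1 for all~$j$, so $\sum_{j=0}^{q-1}\rho^j(t)$ is $t$ times a unit. But we can take $t=\rho(a)-a$ for a local function~$a$ on~$Y$, and then this sum is zero.
\end{proof}

\subsection{Equivariant alterations}\label{subsec:alt}

Let a finite group $H$ act on an integral scheme~$Z$. A \textsl{Galois alteration} consists of a surjection $H'\to H$ of finite groups, with kernel~$N$, and an $H'$-equivariant alteration $Z'\to Z$ such that the $N$-invariants in the function field of~$Z'$ are purely inseparable over that of~$Z$. Over a dense $H$-stable open subset it is finite, and $N$ is transitive on the geometric fibres.

An $H$-stable strict normal crossings divisor is \textsl{$H$-strict} if any two components in the same orbit are equal or disjoint. Let $T$ be regular of dimension one. A pair $(Z,D)$ over~$T$ is \textsl{semistable} if there is a finite set $E$ of closed points of~$T$ with the following properties. Away from~$E$, the scheme $Z$ is smooth over~$T$ and $D$ has relative normal crossings. Near a fibre over~$E$ with uniformiser~$\varpi$, the pair is \'etale locally given by $x_1\cdots x_a=\varpi$ in an affine space over~$T$, with $D=\{x_1\cdots x_b=0\}$ and $b\geqslant a\geqslant 1$.

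\begin{theorem}[de Jong, Gabber]\label{thm:alt}
Let $T$ be the spectrum of a finite extension of~$k$, the spectrum of a complete discrete valuation ring, or a smooth proper curve over~$k$. Let $Z\to T$ be a proper dominant $H$-equivariant morphism of integral schemes with geometrically irreducible generic fibre, and let $Z_0\subsetneq Z$ be closed and $H$-stable. Then there is a Galois alteration $Z'\to Z$ with $Z'$ regular, and an $H'$-strict divisor $D$ that contains the preimage of~$Z_0$. If $\dim T=1$, one can arrange that $Z'\to T$ factors equivariantly through a regular integral scheme $T'$ finite over~$T$, and that $(Z',D)$ is semistable over~$T'$.
\end{theorem}

This is \cite[Thm.\,5.9]{dJ} with Gabber's refinement \cite[Sect.\,4.4]{Vid}, in the form of \cite[Lemme\,3.8]{Zhe}. There $Z'$ is the top of a tower of nodal curves over~$T'$ with regular total spaces, and semistability is read off locally on~$T'$.

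An action of $H$ on a model will always cover a homomorphism $H\to G$, and we write $\Omega_H$ for the preimage of~$\Omega$. Suppose that $H$ acts on an integral model~$Z$ with $Z^\circ\neq\varnothing$. Normalise~$Z$, apply Theorem~\ref{thm:alt} to its Stein factorisation over~$S$, and keep only the components of~$D$ that lie over~$B$. This gives a Galois alteration which is \emph{good, has $H'$-strict boundary, and is semistable in the arithmetic case}.

\section{Traces of defects}\label{sec:traces}

We fix a datum. In Section~\ref{subsec:defects} we introduce its 2-category of defects. In Section~\ref{subsec:cyclic} we show that \eqref{eq:lambdaZ} is a trace, and in Section~\ref{subsec:singular} we evaluate this trace on symmetries of arbitrary models.

\subsection{The 2-category of defects}\label{subsec:defects}

A \textsl{defect} of degree $\sigma$ from a model $Z$ to a model $Z'$ is a complex on $Z^\circ\times_{V,\sigma}Z'^\circ$ that has coherent homology and finite Tor-dimension over~$Z^\circ$. If $Z^\circ$ is regular, this just means a bounded coherent complex. Defects compose by convolution, and degrees multiply. The graph of a morphism $\varphi\colon Z'\to Z$ is a defect~$\varphi_*$. If $Z^\circ$ is regular, its transpose is a defect~$\varphi^*$. For an action of~$H$ on~$Z$, the $h_*$ are the \textsl{symmetry defects}.

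Complexes on fibre products over $V$ are the same as colimit-preserving functors that are linear over the category of quasi-coherent complexes on~$V$, see \cite{BFN}. Taking the direct sum over all degrees, models and defects therefore form a category enriched in small stable $\infty$-categories. Connective algebraic $K$-theory is lax monoidal \cite{BGT}. Applying it with rational coefficients to all categories of defects \cite{GH}, we obtain a dg category $\mathcal K$ over~$\Q$ with homology in non-negative degrees. Morphisms of models act on it by $\varphi\mapsto\varphi_*$. For good~$Z$, the theorem of the heart \cite{Bar} gives
\begin{equation}\label{eq:Hom}
\mathcal K(Z,Z')\simeq\bigoplus_{\sigma\in G}G\big(Z^\circ\times_{V,\sigma}Z'^\circ\big)_\Q\,,
\end{equation}
where $G(-)$ is the $K$-theory of coherent sheaves on the underlying classical scheme.

Let $\mathcal G\subset\mathcal K$ be the full subcategory of good models, and let $\mathcal C=H_0\mathcal G$. For an endomorphism $c=(c_\sigma)_{\sigma\in G}$ of $Z$ in~$\mathcal C$ we set
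\[
\lambda(c)=\sum_{\sigma\in\Omega}\lambda_Z(c_\sigma)\in\CH_0(\Phi)_\Q\,.
\]

\subsection{Moving defects around the circle}\label{subsec:cyclic}

\begin{proposition}\label{prop:cyclic}
For all $c\colon Z_1\to Z_2$ and $c'\colon Z_2\to Z_1$ in~$\mathcal C$ we have $\lambda(c\circ c')=\lambda(c'\circ c)$.
\end{proposition}

\begin{proof}
The morphisms $c$ that satisfy this for all~$c'$ are closed under linear combinations and composition. The group $G_0(Z_1^\circ\times_{V,\sigma}Z_2^\circ)_\Q$ is spanned by the direct images of structure sheaves of alterations, one for each integral closed subscheme. By Section~\ref{subsec:alt} these alterations can be taken to come from good models. Hence $c$ is a linear combination of morphisms $\varphi_{2*}\circ\varphi_1^*$, where the $\varphi_i$ are morphisms of good models. Transposition reverses composition, exchanges $\varphi_*$ with~$\varphi^*$, and preserves~$\lambda$ because $\Omega=\Omega^{-1}$. So we may assume that $c=\varphi_*$ for a morphism $\varphi\colon Z'\to Z$ of good models.

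We may also assume that $c'$ is homogeneous. The two composites then have conjugate degrees, which we may assume to lie in~$\Omega$. Write $\varphi^*D_i=\sum_jm_{ij}D'_j$. This gives a map $\A^{n'}\to\A^n$. With $Q=Z\times_{\A^n}Z'$ we have morphisms
\[
P'=Z'\times_{\A^{n'}}Z'\xrightarrow{\ \psi\ }Q\xrightarrow{\ 1\times\varphi\ }P\,,\qquad
\gamma=(\varphi,1)\colon Z'\longrightarrow Q\,.
\]
The map $1\times\varphi$ is proper, the base change of $\Delta$ along it is~$\gamma$, and $\gamma=\psi\circ\Delta'$.

We claim that $\psi$ has finite Tor-dimension. It is a base change of $Z'\to Z\times_{\A^n}\A^{n'}$, so it suffices to show that this last stack is regular. Locally it has an atlas cut out in $Z\times\mathbb A^{n'}\times\Gm^n$ by the equations $x_i=u_i\prod_jy_j^{m_{ij}}$. Fix a point of the atlas. If $x_i$ is a unit there, the $i$-th equation eliminates~$u_i$. Otherwise it is congruent to $x_i$ modulo the $y_j$ that vanish at the point. The vanishing $x_i$ and~$y_j$ are part of a regular system of parameters, so the atlas is regular.

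Now extend $c'$ to the class of a bounded coherent complex $\N$ on~$Q$, supported on the closure of the support of~$c'$. Then $(1\times\varphi)_*\N$ extends $\varphi_*\circ c'$, and the bounded complex $\psi^*\N$ extends $c'\circ\varphi_*$. Both have supports as required in Section~\ref{subsec:log}, since the conditions defining $P_\sigma$ are closed and pulled back from $X$ and~$Y$. We have
\[
\Tor^P_q(\Oo_\Delta,\N)\cong H_q(\gamma^*\N)\cong\Tor_q^{P'}(\Oo_{\Delta'},\psi^*\N)
\]
as sheaves on~$Z'$. By Proposition~\ref{prop:KS}(i), the left-hand side computes $\lambda(\varphi_*\circ c')$ and the right-hand side computes $\lambda(c'\circ\varphi_*)$.
\end{proof}

\subsection{Symmetry defects on singular models}\label{subsec:singular}

Any model $Z$ defines a right $\mathcal G$-module $\M(Z)=\mathcal K(-,Z)$, which is representable if $Z$ is good. By \eqref{eq:Hom} it depends only on the reduction of~$Z^\circ$. For a closed subscheme $Z_0\subset Z$ we write $\M(Z,Z_0)$ for the cone of $\M(Z_0)\to\M(Z)$.

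\begin{lemma}\label{lem:descent}
Let $Z'\to Z$ be a morphism of models over~$Y$, and let a finite group $N$ act on~$Z'$ over~$Z$. Let $Z_0\subset Z$ be closed, with preimage~$Z_0'$. Assume that $Z'\setminus Z_0'\to Z\setminus Z_0$ is finite and surjective, and that $N$ is transitive on its geometric fibres. Then $\M(Z',Z_0')_N\to\M(Z,Z_0)$ is an equivalence.
\end{lemma}

\begin{proof}
Evaluate on a good model. By \eqref{eq:Hom} and Quillen's localisation theorem, we must show that pushforward induces an equivalence $(G(W')_\Q)_N\to G(W)_\Q$. Here $W'\to W$ is a base change of $Z'\setminus Z_0'\to Z\setminus Z_0$. Localisation, d\'evissage and noetherian induction reduce this to the case where $W$ is the spectrum of a field~$F$ and $W'$ is reduced. Replacing $N$ by the stabiliser of a point, we may assume that $W'=\Spec F'$. Then $F'/F$ is normal and $N$ surjects onto $\operatorname{Aut}(F'/F)$.

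Pullback followed by pushforward is multiplication by $[F':F]$. Pushforward followed by pullback is a positive multiple of $\sum_{\nu\in N}\nu$, as one sees from a composition series of the bimodule $F'\otimes_FF'$. This proves the claim.
\end{proof}

\begin{lemma}
For every model $Z$, the module $\M(Z)$ is perfect.
\end{lemma}

\begin{proof}
We use induction on $\dim Z$, and may assume that $Z$ is reduced and $Z^\circ$ is dense. Lemma~\ref{lem:descent}, applied to the disjoint union of the irreducible components, reduces us to integral~$Z$. Choose a good Galois alteration~$Z'$ and a nowhere dense $Z_0$ as in the lemma. Then $\M(Z,Z_0)$ is a direct summand of $\M(Z',Z_0')$. The module $\M(Z')$ is representable, and $\M(Z_0)$ and $\M(Z_0')$ are perfect by induction.
\end{proof}

Since $\mathcal G$ has no negative homology, there is a functor $\mathcal G\to\mathcal C$. Extension of scalars takes a perfect $\mathcal G$-module to a bounded complex of finitely generated projective $\mathcal C$-modules. For a chain endomorphism $u=(u_i)$ of such a complex we put $\lambda(u)=\sum_i(-1)^i\lambda(u_i)$, where $\lambda(u_i)$ is the sum of the values of $\lambda$ on the diagonal entries of a matrix for~$u_i$. By Proposition~\ref{prop:cyclic} this is well defined, cyclic and invariant under homotopy. It is additive on cones, because a map induced on a cone is triangular.

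If $H$ acts on a model~$Z$, we thus obtain a class function
\[
\lambda(h,Z):=\lambda\big(h_*\text{ on }\M(Z)\big)\in\CH_0(\Phi)_\Q\,,\qquad h\in\Omega_H\,.
\]
If $Z$ is a disjoint union of pieces permuted transitively by~$H$, this function is induced from the stabiliser of one piece. Suppose next that the situation of Lemma~\ref{lem:descent} is equivariant for a surjection $H'\to H$ with kernel~$N$. Then $\M(Z,Z_0)$ is the image of the idempotent $|N|^{-1}\sum_{\nu\in N}\nu$ on $\M(Z',Z_0')$, and so
\begin{equation}\label{eq:descent}
\lambda(h,Z)-\lambda(h,Z_0)=\frac1{|N|}\sum_{h'\mapsto h}\big(\lambda(h',Z')-\lambda(h',Z_0')\big)\,.
\end{equation}

\begin{lemma}\label{lem:compare}
For the datum of Section~\ref{subsec:Swan} we have $\lambda(\sigma,Y)=\lambda(\sigma)$ for all $\sigma\in\Omega$.
\end{lemma}

\begin{proof}
Let $\varphi\colon Z\to Y$ be as in \eqref{eq:Lefschetz}. As $V$ is smooth, $\varphi^*$ is a defect. The composite $\varphi_*\circ\varphi^*$ is multiplication by the class $a=[\varphi_*\Oo_{Z^\circ}]\in K_0(V)_\Q$. It has rank~$m$, so it is invertible. Cyclicity gives
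\[
\lambda(\sigma,Y)=\lambda\big(\varphi^*\circ\sigma_*\circ a^{-1}\circ\varphi_*\big)\,.
\]
If we replace $a^{-1}$ by $1/m$, the right-hand side becomes \eqref{eq:Lefschetz}. The difference $a^{-1}-1/m$ has rank zero. It therefore contributes the pullback under $\varphi\times\varphi$ of a class on~$\Gamma_\sigma$ of dimension less than $\dim V$. By Riemann--Roch \cite[Thm.\,18.3]{Ful} this pullback is rationally a class of dimension less than $\dim V$ as well. So it contributes zero, by Proposition~\ref{prop:KS}(ii).
\end{proof}

\section{Symmetry defects on semistable models}\label{sec:semistable}

We now compute amplitudes on regular models with an $H$-strict divisor~$D$. Section~\ref{subsec:residue} removes the divisor, and Section~\ref{subsec:fibres} states a product formula for semistable pairs. It is proved over a curve in Section~\ref{subsec:curve} and over a valuation ring in Section~\ref{subsec:trait}.

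In this section $D_1,\dots,D_n$ denote the unions of the $H$-orbits of components of~$D$. They are regular and $H$-stable. Using them in place of the components does not change the logarithmic product near~$\Delta$. It ensures that every $h\in H$ has a graph $\Gamma_h\subset P$ that is isomorphic to~$Z$. We put $D_J=\bigcap_{j\in J}D_j$ and $D_\varnothing=Z$.

\subsection{Removing the boundary}\label{subsec:residue}

Let $Z$ be a smooth proper $k$-scheme over~$Y_k$ with an action of~$H$ and an $H$-strict divisor~$D$, not necessarily related to~$B$. For $h\in\Omega_H$ we write
\[
L(h;Z,D)\in\CH_0(\Phi)_\Q
\]
for the pushforward of $\Delta^![\Gamma_h]$, and we abbreviate $L(h;Z)=L(h;Z,\varnothing)$. For a geometric datum and a good model with boundary~$D$, Proposition~\ref{prop:KS}(ii) says that $\lambda(h,Z)=L(h;Z,D)$.

\begin{lemma}\label{lem:residue}
We have $L(h;Z,D)=\sum_{J\subset\{1,\dots,n\}}(-1)^{|J|}L(h;D_J)$.
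\end{lemma}

\begin{proof}
For $J\subset\{1,\dots,n\}$, let $F_J(Z)$ be the derived intersection of $\Gamma_h$ and $\Delta$ in $Z\times_{\A^J}Z$. Fix $i\notin J$. The $h$-invariant map $Z\to\A$ given by~$D_i$ induces a map
\[
F_J(Z)\longrightarrow\A\times_{\A\times\A}\A=\big[\Spec k[x,u^{\pm1}]/(x(u-1))\,\big/\,\Gm\big]\,,
\]
under which $x$ is an equation of~$D_i$ and $u=h^*(x)/x$. Derived fixed loci commute with fibre products. Hence the preimage of $\{x=0\}$ is $F_J(D_i)$, and the preimage of $\{u=1\}$ is $F_{J\cup\{i\}}(Z)$. Pulling back the $\Gm$-equivariant exact sequence
\[
0\longrightarrow\Oo/(x)\xrightarrow{\ u-1\ }\Oo/(x(u-1))\longrightarrow\Oo/(u-1)\longrightarrow0
\]
gives $[\Oo_{F_{J\cup\{i\}}(Z)}]=[\Oo_{F_J(Z)}]-[\Oo_{F_J(D_i)}]$ in $G_0$ of the fixed scheme of~$h$. All three complexes are bounded, because the diagonals involved are regular immersions. Now iterate and apply Riemann--Roch.
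\end{proof}

\subsection{The product formula}\label{subsec:fibres}

Let $(Z,D)$ be semistable over an integral scheme~$T$, equivariantly for~$H$, with $D$ an $H$-strict divisor. We consider two situations.
\begin{enumerate}
\item[(a)] The datum is geometric, $T$ is a smooth proper curve, and $D$ is the preimage of the finite set~$E$. We require that $E$ contains the ramification points of $T\to T/H$ and the preimage of the support of a canonical divisor of~$T/H$. This can always be achieved by enlarging~$E$.
\item[(b)] The datum is arithmetic, $T$ is finite over~$S$, the set $E$ consists of its closed point, and $Z$ is a good model with boundary~$D$.
\end{enumerate}
Number the $D_i$ such that $D_1,\dots,D_r$ are those that lie over~$E$.

For $v\in E$, let $H_v\subset H$ be the stabiliser and $I_v\subset H_v$ the kernel of the action on~$k(v)$. Let $\bar I_v$ be the image of $I_v$ in $\operatorname{Aut}(T)$, and let $\varpi$ be a uniformiser at~$v$. The \textsl{Swan character} of~$\bar I_v$ is
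\[
\sw_v(\tau)=-\operatorname{ord}_v\big(\tau(\varpi)/\varpi-1\big)\quad\text{for }\tau\neq1\,,\qquad \sw_v(1)=-\sum_{\tau\neq1}\sw_v(\tau)\,.
\]
It is a character by the classical Hasse--Arf theorem, and the different of $T\to T/H$ has exponent $\sw_v(1)+|\bar I_v|-1$ at~$v$, see \cite[Ch.\,IV and VI]{Ser1}. We write $\operatorname{reg}_v$ for the regular character of~$\bar I_v$, and regard both as characters of~$I_v$.

Let $D_{J,v}$ be the part of $D_J$ over~$v$. If $J$ meets $\{1,\dots,r\}$, it is smooth and proper over~$k(v)$. For $h\in\Omega_{H_v}$ we put
\begin{equation}\label{eq:mu}
\mu_v(h)=\sum_J(-1)^{|J|-1}\,\big|J\cap\{1,\dots,r\}\big|\;L(h;D_{J,v})\,.
\end{equation}

\begin{proposition}\label{prop:product}
There are integers $\kappa_v$, constant on $H$-orbits, with the following property. Put $\theta_v=\sw_v+\kappa_v\operatorname{reg}_v$. Then for all $h\in\Omega_H$ the class
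\begin{equation}\label{eq:product}
-\sum_{v\in E,\ h\in I_v}\theta_v(h)\,\mu_v(h)
\end{equation}
equals $L(h;Z,D)$ in situation (a), and $\lambda(h,Z)$ in situation (b).
\end{proposition}

We first describe the geometry common to both situations. Let $T\to\A$ be given by~$E$, let $\A^n\to\A$ be the product of the first $r$ factors, and put $\mathcal T=T\times_\A\A^n$. The local equations of a semistable pair show that $Z\to\mathcal T$ is smooth. Since $\A^n\to\A$ is flat, so is $P\to T\times_\A T$. The preimage of the diagonal of~$T$ is
\[
P_1=Z\times_{\mathcal T}Z\,.
\]
It is smooth over~$Z$, so $\Delta$ factors through a regular immersion $\Delta_1\colon Z\to P_1$.

\begin{lemma}\label{lem:fibre}
Let $h\in I_v\cap\Omega_H$, and suppose that its image $\tau$ satisfies $\tau(\varpi)/\varpi\equiv1$ at~$v$. Then the fibre $\Gamma_{h,v}$ of $\Gamma_h$ over~$v$ lies in~$P_1$, and $\Delta_1^![\Gamma_{h,v}]$ pushes forward to $\mu_v(h)$.
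\end{lemma}

\begin{proof}
The assumption says that the graph of~$\tau$ meets the diagonal of $T\times_\A T$ at~$v$, which gives the first claim. The fibre $Z_v$ is reduced, so $[\Gamma_{h,v}]$ is the sum of the graphs of~$h$ on the $D_{i,v}$ with $i\leqslant r$.

The locus in $\mathcal T$ over~$v$ where the $i$-th section vanishes is $\Spec k(v)\times\A^{n-1}$, because the $i$-th line bundle is determined by the others. Hence the restriction of~$P_1$ to~$D_{i,v}$ is the logarithmic product of~$D_{i,v}$ over~$k(v)$, with respect to the divisors $D_j$, $j\neq i$. This is open and closed in the logarithmic product over~$k$. As $\Delta_1$ is a section of a smooth morphism, $\Delta_1^!$ is compatible with this restriction. By Lemma~\ref{lem:residue}, the $i$-th graph thus contributes $\sum_{J\ni i}(-1)^{|J|-1}L(h;D_{J,v})$. Summing over~$i$ gives \eqref{eq:mu}.
\end{proof}

\subsection{Proof over a curve}\label{subsec:curve}

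In situation (a), the diagonal of $T\times_\A T$ is a Cartier divisor whose normal bundle is dual to $\Omega^1_T(\log E)$. Its preimage $P_1\subset P$ is a Cartier divisor as well, and functoriality of Gysin maps gives
\[
\Delta^![\Gamma_h]=\Delta_1^!\big(P_1\cdot[\Gamma_h]\big)\,.
\]
Let $\tau$ be the automorphism of~$T$ induced by~$h$.

If $\tau\neq1$, its graph meets the diagonal in the divisor $-\sum_v\sw_v(\tau)\,v$, where the sum is over the $v$ with $h\in I_v$. Hence $P_1\cdot[\Gamma_h]=-\sum_v\sw_v(\tau)[\Gamma_{h,v}]$.

If $\tau=1$, then $\Gamma_h\subset P_1$, and $P_1\cdot[\Gamma_h]$ is the pullback of $-c_1(\Omega_T^1(\log E))$. Let $K_0$ be the chosen canonical divisor of $T/H$, and let $E_0$ be the image of~$E$. Let $\kappa_v$ be the multiplicity of $K_0+E_0$ at the image of~$v$. By the Hurwitz formula, $\Omega^1_T(\log E)$ is represented by
\[
\sum_{v\in E}\big(\sw_v(1)+\kappa_v|\bar I_v|\big)\,v=\sum_{v\in E}\theta_v(1)\,v\,.
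\]

In both cases $P_1\cdot[\Gamma_h]=-\sum_v\theta_v(h)[\Gamma_{h,v}]$. Lemma~\ref{lem:fibre} applies whenever $\theta_v(h)\neq0$, and yields \eqref{eq:product}. \qed

\subsection{Proof over a valuation ring}\label{subsec:trait}

In situation (b), write $T=\Spec\Oo'$ and let $\tau$ be the image of~$h$. If $h\notin I_v$, then $h$ has no fixed point in the special fibre, and both classes vanish. So let $h\in I_v$. Let $f$ be the minimal polynomial of~$\varpi$ over the maximal unramified subextension of $\Oo'/\Oo_K$. The diagonal and the graph of~$\tau$ lie in the open and closed part $\Spec R$ of $T\times_\A T$, where
\[
R=\Oo'[u^{\pm1}]/(F)\,,\qquad F=f(u\varpi)=(u-1)\,F_1(u)\,.
\]
They are given by $u=1$ and $u=\tau(\varpi)/\varpi$, respectively.

The Koszul matrix factorisation $(u-1,F_1)$ of~$F$ provides a 2-periodic free resolution of $R/(u-1)$. By flatness it pulls back to a resolution of $\Oo_{P_1}$ over~$\Oo_P$. Hence $\mathcal E=\Oo_{P_1}\otimes_P\Oo_{\Gamma_h}$ is represented, as a complex on~$P$, by
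\[
\Oo_{\Gamma_h}\xleftarrow{\ a\ }\Oo_{\Gamma_h}\xleftarrow{\ b\ }\Oo_{\Gamma_h}\xleftarrow{\ a\ }\Oo_{\Gamma_h}\xleftarrow{\ b\ }\cdots,\qquad
(a,b)=\begin{cases}\big(\tau(\varpi)/\varpi-1,\ 0\big)&\tau\neq1,\\ \big(0,\ \varpi f'(\varpi)\big)&\tau=1.\end{cases}
\]
The non-zero entry is not a zero divisor, so $\mathcal E$ is the direct sum of its shifted homology sheaves on~$P$. For $\tau\neq1$ these are $\Oo_{\Gamma_h}/a$ in all even degrees $\geqslant 0$. For $\tau=1$ they are $\Oo_{\Gamma_h}$ in degree~0 and $\Oo_{\Gamma_h}/b$ in all odd positive degrees.

Consider the spectral sequence of sheaves
\[
\Tor_i^{P_1}\big(\Oo_\Delta,H_j(\mathcal E)\big)\Longrightarrow\Tor^P_{i+j}(\Oo_\Delta,\Oo_{\Gamma_h})\,.
\]
It degenerates. To see this locally, lift a regular sequence for $\Delta_1$ to functions on~$P$. Then $\Oo_\Delta\otimes_{P_1}-$ is the tensor product over~$\Oo_P$ with their Koszul complex, and $\mathcal E$ splits over~$\Oo_P$.

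Only finitely many $i$ occur. So the class \eqref{eq:stable} is $[\Delta_1^*(\Oo_{\Gamma_h}/a)]$ for $\tau\neq1$, and $-[\Delta_1^*(\Oo_{\Gamma_h}/b)]$ for $\tau=1$. We filter by powers of~$\varpi$ and apply Riemann--Roch and Lemma~\ref{lem:fibre}. This gives
\[
\lambda(h,Z)=\operatorname{ord}_v(a)\,\mu_v(h)\quad\text{for }\tau\neq1\,,\qquad \lambda(h,Z)=-\operatorname{ord}_v(b)\,\mu_v(h)\quad\text{for }\tau=1\,.
\]
In the first case $\operatorname{ord}_v(a)=-\sw_v(\tau)$. In the second, let $\delta$ be the exponent of the different of $T/H$ over~$S$. Since $f'(\varpi)$ generates the different of~$T$ over~$S$, transitivity gives
\[
\operatorname{ord}_v(b)=\sw_v(1)+(1+\delta)\,|\bar I_v|\,.
\]
So \eqref{eq:product} holds with $\kappa_v=1+\delta$. \qed

\section{Integrality}\label{sec:integrality}

In Section~\ref{subsec:characters} we prove Theorem~\ref{thm:character} by induction on the dimension. Theorem~\ref{thm:main} follows in Section~\ref{subsec:proof}, and Section~\ref{subsec:examples} gives examples.

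\subsection{Amplitudes are characters}\label{subsec:characters}

Since $k$ need not be algebraically closed, the induction must keep track of inertia subgroups. For a normal subgroup $I\subset H$, let $\R(H,I)$ be the group of functions $\Omega_H\to\CH_0(\Phi)_\Q$ of the form
\[
h\longmapsto\sum_j\big(\Ind_I^H\psi_j\big)(h)\,z_j\,,
\]
where the $\psi_j$ are integer-valued virtual characters of~$I$ and $z_j\in\CH_0(\Phi)$. These groups have three properties.
\begin{enumerate}
\item[(R1)] If $H_1\subset H$ and $I_1\subset H_1\cap I$ is normal in~$H_1$, then induction maps $\R(H_1,I_1)$ into $\R(H,I)$.
\item[(R2)] If $H'\to H$ is surjective and $I'$ is the preimage of~$I$, then averaging over the fibres maps $\R(H',I')$ into $\R(H,I)$.
\item[(R3)] If $\theta$ is an $H$-invariant integer-valued virtual character of~$I$, extended by zero to~$H$, then $\theta\cdot\R(H,I)\subset\R(H,I)$.
\end{enumerate}
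The first is transitivity of induction. The second holds because averaging a character amounts to taking invariants under the kernel. The third follows from $\theta\cdot\Ind_I^H\psi=\Ind_I^H(\theta\psi)$.

Let $H$ act on a model~$Z$. In the geometric case, suppose also given an equivariant map $Z\to\Spec k'$, where $k'$ is a finite extension of~$k$ with $H$-action, and let $I$ be the kernel of the action on~$k'$. In the arithmetic case put $I=H$. We call $Z$, with these structures, \textsl{admissible} if $\lambda(-,Z)\in\R(H,I)$. Closed subschemes and alterations inherit the field~$k'$.

\begin{lemma}\label{lem:reduce}
Assume that all models of dimension less than~$d$ are admissible.
\begin{enumerate}
\item[(i)] If all integral models of dimension~$d$ are admissible, then so are all models of dimension~$d$.
\item[(ii)] An integral model of dimension~$d$ is admissible if it has an admissible Galois alteration.
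\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply \eqref{eq:descent} with $N=1$ to the disjoint union of the reduced irreducible components, and use (R1). For (ii), use \eqref{eq:descent} and (R2). In both cases $Z_0$ and $Z_0'$ can be taken to have dimension less than~$d$.
\end{proof}

\begin{proposition}\label{prop:closed}
For a geometric datum with $B=\varnothing$, all models are admissible.
\end{proposition}

\begin{proof}
For smooth models we now have $\lambda(h,Z)=L(h;Z)$. We use induction on $d=\dim Z$. By Lemma~\ref{lem:reduce} we may assume that $Z$ is integral.

Let $d=0$, so $Z=\Spec k''$. Let $I''\subset I$ be the kernel of the action on~$k''$. Then $L(h;Z)$ is the image of~$[Z]$ if $h\in I''$, and zero otherwise. If $I''$ does not meet~$\Omega_H$, there is nothing to prove. If it does, $Z$ maps to~$\Phi$. This map is $H$-invariant, so it factors through $\Spec(k'')^H$, whose class defines $z\in\CH_0(\Phi)$. As $k''$ has degree $[H:I'']$ over $(k'')^H$, we get $L(-;Z)=(\Ind_{I''}^H1)\,z$.

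Let $d\geqslant1$. Choose an $H$-invariant rational function on~$Z$ that is transcendental over~$k$, and replace $Z$ by the normalisation of the closure of its graph. The Stein factorisation of the resulting map to~$\mathbb P^1_k$ is a smooth proper curve over~$k'$. By Theorem~\ref{thm:alt} and Lemma~\ref{lem:reduce}(ii), we may assume that we are in situation (a) of Section~\ref{subsec:fibres}, with $T$ a curve over~$k'$. Lemma~\ref{lem:residue} and Proposition~\ref{prop:product} give
\[
L(-;Z)=-\sum_{J\neq\varnothing}(-1)^{|J|}L(-;D_J)-\sum_{v\in E/H}\Ind_{H_v}^H(\theta_v\,\mu_v)\,,
\]
where $\theta_v$ is extended by zero to~$H_v$. The first sum lies in $\R(H,I)$ by induction. The induction hypothesis for the $D_{J,v}$, with group $H_v$ and field $k(v)$, shows that $\mu_v\in\R(H_v,I_v)$. By (R3) the same holds for $\theta_v\mu_v$. Finally $I_v\subset I$ because $k'\subset k(v)$, so the second sum lies in $\R(H,I)$ by (R1).
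\end{proof}

\begin{proposition}\label{prop:all}
For every datum, all models are admissible.
\end{proposition}

\begin{proof}
We again use induction on the dimension. If $Z^\circ$ is empty, then $\M(Z)=0$. Otherwise, by Lemma~\ref{lem:reduce} and Section~\ref{subsec:alt}, we may assume that $Z$ is good with $H$-strict boundary~$D$, and semistable in the arithmetic case. We apply Proposition~\ref{prop:closed} to the geometric datum $(Y_k,X_k,\varnothing,\Phi)$.

In the geometric case $\lambda(-,Z)=\sum_J(-1)^{|J|}L(-;D_J)$ by Lemma~\ref{lem:residue}, and every term lies in $\R(H,I)$. In the arithmetic case $\lambda(-,Z)=-\theta_v\mu_v$ by Proposition~\ref{prop:product}, and $\mu_v\in\R(H,I_v)$. By (R3) and (R1) the product lies in $\R(H,H)$.
\end{proof}

Theorem~\ref{thm:character} is the case $Z=Y$, $H=G$ (and $k'=k$) of Proposition~\ref{prop:all}, combined with Lemma~\ref{lem:compare}. Its last sentence holds because an integer-valued virtual character takes the same value on all generators of a cyclic subgroup.

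\subsection{Proof of the main theorem}\label{subsec:proof}

Let $\Lambda$ be the image of $\CH_0(\Sigma_X)$ in $\CH_0(\Sigma_X)_\Q$, and let $\Psi=\sum_j\psi_jz_j$ be as in Theorem~\ref{thm:character}. The Brauer character $\beta$ agrees with a virtual character~$\chi$ on elements of order prime to~$\ell$, see \cite[Ch.\,18]{Ser2}. Put $\chi_0=\chi(1)-\chi$.

Let $e_1$ and $e_2$ be the indicator functions of the set of $p$-elements and of~$\Omega$. We have $\chi_0(1)=0$. By Lemma~\ref{lem:tame}, $\Psi$ vanishes on those elements of~$\Omega$ that are not $p$-elements. Hence \eqref{eq:Swan} can be written in two ways:
\begin{equation}\label{eq:twoways}
\Sw(\mathcal F)=\frac1{|G|}\sum_{\sigma\in G}(e_1\chi_0\Psi)(\sigma)=\frac1{|G|}\sum_{\sigma\in G}(e_2\chi_0\Psi)(\sigma)\,.
\end{equation}

Write $|G|=p^am$ with $m$ prime to~$p$. We claim that $me_1$ and $p^ae_2$ are virtual characters. By Brauer's characterisation of characters \cite[Sect.\,11.1]{Ser2}, it suffices to check this on nilpotent subgroups. Such a subgroup is a product $N_p\times N'$ of a $p$-group and a group of order prime to~$p$. On it, $|N'|\,e_1$ is the regular character of~$N'$, and $|N_p|\,(1-e_2)$ is the regular character of~$N_p$. This proves the claim.

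The average of a virtual character over~$G$ is an integer. So \eqref{eq:twoways} shows that both $m\Sw(\mathcal F)$ and $p^a\Sw(\mathcal F)$ lie in~$\Lambda$. Since $m$ and $p^a$ are coprime, $\Sw(\mathcal F)\in\Lambda$.

If $k$ is finite, the groups $\CH_0(\Sigma_X)$ are finitely generated \cite{KaSa}. The lifts of $\Sw(\mathcal F)$ to $\CH_0(\Sigma_X)$ then form a non-empty finite set for each~$X$. These sets form a cofiltered system under pushforward, so their inverse limit is non-empty. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Examples}\label{subsec:examples}

\subsubsection*{Cyclic covers}

Let $G$ be cyclic of order $p^2$, with generator~$\sigma$. By Theorem~\ref{thm:character}, $\lambda$ takes only the two values $\lambda(\sigma)$ and $\lambda(\sigma^p)$. For sheaves of rank one and of order $p$ and $p^2$, formula \eq&ref{eq:Swan} gives the Swan classes
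\[
\lambda(\sigma)\qquad\text{and}\qquad\lambda(\sigma)+\frac1p\big(\lambda(\sigma^p)-\lambda(\sigma)\big)\,.
\]
Hence $\lambda(\sigma)\in\Lambda$, although it was defined with the denominator $\deg\varphi$. Moreover
\[
\lambda(\sigma^p)\equiv\lambda(\sigma)\pmod{p\Lambda}\,.
\]
For a totally ramified extension of~$K$, this is the classical congruence between the lower ramification breaks.

\subsubsection*{Euler characteristics and conductors}

Up to sign, the degree of the Swan class is
\[
\chi_c(U_{\bar k},\mathcal F)-\operatorname{rk}\mathcal F\cdot\chi_c(U_{\bar k})
\qquad\text{or}\qquad
\Sw_KH_c^*(U_{\bar K},\mathcal F)-\operatorname{rk}\mathcal F\cdot\Sw_KH_c^*(U_{\bar K},\Q_\ell)
\]
in the geometric and arithmetic case, respectively. These are the main formulas of \cite{KS08} and \cite{KS13}. They write each difference as a sum of local terms, one for every connected component of~$\Sigma_X$. Theorem~\ref{thm:main} shows that each local term is an integer, and that it is divisible by the greatest common divisor of the degrees of the closed points of that component.

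\end{document}
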